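\documentclass[oneside, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
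\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Weight polynomials of $\Hom(\pi_1\Sigma,\GL_n(\C))$ and its quotient]{The weight polynomials of the representation variety $\Hom(\pi_1\Sigma,\GL_n(\C))$ and of its quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $E$-polynomial of the singular character variety $\Hom(\pi_1\Sigma,\GL_n(\C))\git\GL_n(\C)$ for every closed surface $\Sigma$ and every $n$. The same formula counts the absolutely irreducible representations of $\pi_1\Sigma$ over finite fields. For $\Sigma$ orientable of genus at least two, we also obtain the weight series of the $\GL_n(\C)$-equivariant cohomology of $\Hom(\pi_1\Sigma,\GL_n(\C))$, the $E$-polynomials for $\SL_n(\C)$ and its quotients, and a closed formula for their Euler characteristics.
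\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We will calculate, in every rank, the weight polynomials attached to the space of flat complex vector bundles on a closed surface. Let $\Sigma$ be a closed connected surface with Euler characteristic $\chi$ and fundamental group $\Gamma$. The spaces in question are the representation variety and the character variety,
\[
R_n=\Hom(\Gamma,\GL_n(\C))\quad\textnormal{and}\quad M_n=R_n\git\GL_n(\C)\,.
\]
For the torus they are well understood. Baird \cite{Baird} identified the rational equivariant cohomology of $R_n$ with a ring of invariants, and Gritschacher \cite{Grit} has given a presentation of the integral ring. Both use that every irreducible representation is one-dimensional. In higher genus there are irreducible representations of every dimension, and the reducible ones make $R_n$ and $M_n$ singular. Most of the literature, following Atiyah and Bott \cite{AB}, avoids the singularities by taking the rank and the degree coprime. In that setting Hausel and Rodriguez-Villegas \cite{HRV} found the $E$-polynomial for all $n$.

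Much less is known about $M_n$ itself. The $E$-polynomial was calculated for $\SL_2(\C)$ by Logares, Mu\~noz and Newstead \cite{LMN} and by Mart\'inez and Mu\~noz \cite{MM}. Baraglia and Hekmati \cite{BH} reached rank three for orientable surfaces and rank two for non-orientable ones. These calculations list the possible types of reducible representations one by one, and the recent survey \cite{Zamora} regards rank four and above as intractable. The equivariant cohomology of $R_n$ was studied in rank two in \cite{DWWW}. The intersection cohomology of $M_n$ is related to the coprime theory in all ranks \cite{DHS}, but it is a different invariant.

The difficulty is easy to locate. The number of points of $R_n$ over a finite field is given by a classical formula of Frobenius. To pass to $M_n$ one has to discard the representations which are not semisimple. For free groups this was done by Mozgovoy and Reineke \cite{MR}, using that $\Ext^2$ vanishes. For a surface group, $\Ext^2$ obstructs the formation of iterated extensions. In this paper we show that Poincar\'e duality allows one to sum over all these extensions at once.

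\subsection{Our main theorem}
For a partition $\lambda$, let $m_k(\lambda)$ be the number of parts equal to $k$, let $h(x)$ be the hook length of a box $x\in\lambda$, and put
\[
\langle\lambda,\lambda\rangle=\sum_{k\geq1}\Big(\sum_{j\geq k}m_j(\lambda)\Big)^2,\qquad
H_\lambda(q)=q^{-\langle\lambda,\lambda\rangle/2}\prod_{x\in\lambda}(q^{h(x)}-1)\,.
\]
For $c\in\Z$ let $P_c(q,T)=\sum_\lambda H_\lambda(q)^cT^{|\lambda|}$. We write $\Exp(f)=\exp(\sum_{k\geq1}f(q^k,T^k)/k)$ for the plethystic exponential and $\Log$ for its inverse. With $\mu$ the M\"obius function, define
\[
I_k=\frac1k\sum_{r\mid k}\mu(r)(q^{k/r}-1),\qquad
A_k=\frac1{2k}\sum_{r\mid k,\ r\textnormal{ odd}}\mu(r)(q^{k/r}-1)\,,
\]
and $B_k=\frac12(I_k-2\delta_{k,1}-A_{k/2})$, where $A_{k/2}=0$ for odd $k$. If $\Sigma$ is orientable, set
\begin{equation}\label{eq:Zor}
Z(q,T)=\prod_{k\geq1}P_{-\chi}(q^k,T^k)^{I_k}=\Exp\big((q-1)\Log P_{-\chi}\big)\,,
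\end{equation}
and if it is not, set
\begin{equation}\label{eq:Znon}
Z(q,T)=P_{-\chi}(q,T)^2\prod_{k\geq1}P_{-\chi}(q^{2k},T^{2k})^{A_k}\,P_{-2\chi}(q^k,T^{2k})^{B_k}\,.
\end{equation}
Let $K_0=1$, and define $K_1,K_2,\ldots\in\Q(q)$ by
\begin{equation}\label{eq:K}
\sum_\lambda q^{\chi\langle\lambda,\lambda\rangle/2}\,T^{|\lambda|}\prod_{k\geq1}K_{m_k(\lambda)}=\frac1{Z(q,T)}\,.
\end{equation}
Among the partitions of $n$, only $(1^n)$ involves $K_n$, so this is a recursion. The half-integral powers of $q$ cancel, because $\langle\lambda,\lambda\rangle\equiv|\lambda|$ modulo $2$. Finally, define $a_1,a_2,\ldots\in\Q(q)$ by
\begin{equation}\label{eq:a}
\sum_{n\geq0}K_nT^n=\Exp\Big(\frac1{1-q}\sum_{n\geq1}a_nT^n\Big)\,.
\end{equation}

The $E$-polynomial $E(X)$ of a complex variety is the alternating sum of the mixed Hodge polynomials, in variables $u,v$, of the groups $H^i_c(X;\Q)$. Those which occur below depend only on $q=uv$.

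\begin{theorem}\label{thm:main}
For every closed connected surface $\Sigma$, the $a_n$ lie in $\Z[q]$ and
\[
\sum_{n\geq0}E(M_n)\,T^n=\Exp\Big(\sum_{n\geq1}a_nT^n\Big)\,.
\]

Moreover, for a prime power $q$, which must be odd if $\Sigma$ is not orientable, $a_n(q)$ is the number of isomorphism classes of absolutely irreducible $n$-dimensional representations of $\Gamma$ over $\F_q$.
\end{theorem}

The auxiliary functions $K_n$ have a meaning of their own. For a graded vector space $V$ with a weight filtration, let $w(V)=\sum_{i,j}(-1)^i\dim(\mathrm{gr}^W_jV^i)\,q^{j/2}$.

\begin{theorem}\label{thm:equivariant}
Let $\Sigma$ be orientable of genus $g\geq2$. For every $n\geq0$,
\[
w\big(H^\ast_{\GL_n(\C)}(R_n;\Q)\big)=K_n\,.
\]
\end{theorem}

We note some consequences of these theorems and of their proofs.
\begin{enumerate}
\item[(1)] The $E$-polynomial of the irreducible locus in $M_n$ is $a_n$. This follows by comparing Theorem \ref{thm:main} with the main formula of \cite{FNZ}.
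\item[(2)] For orientable $\Sigma$ of genus $g\geq2$, the ordinary cohomology of the singular variety $R_n$ has weight polynomial $K_n\prod_{i=1}^n(1-q^i)$.
\item[(3)] A refinement gives the $E$-polynomials for $\SL_n(\C)$ and its quotients (Theorem \ref{thm:sl}). In genus $g\geq2$, the Euler characteristic $e_n$ of the $\SL_n(\C)$-character variety is a multiplicative function of $n$, with
\[
\sum_{n\geq1}\frac{e_n}{n^s}=\frac{\zeta(s-2g+1)\,\zeta(s-4g+2)}{\zeta(s-2g)\,\zeta(s-2g+2)\,\zeta(s-4g+3)}\,.
\]
\end{enumerate}

Our invariants are alternating sums. We do not determine the individual Betti numbers, nor the ring structure, so in higher genus we obtain less than \cite{Grit} does for the torus. We also do not treat groups outside type $A$.

The main step is an identity which holds in any abelian category with a two-dimensional duality (Theorem \ref{thm:reciprocity}). For preprojective algebras it amounts to a theorem of Bozec, Schiffmann and Vasserot \cite{BSV} combined with Hua's formula \cite{Hua}, and the device of a large framing is familiar from \cite{Hausel, BSV}. By \cite{Davison}, preprojective algebras give local models for $M_n$ in the orientable case, and this suggested the form of (\ref{eq:K}). Our proof of the identity is direct. It uses no local model, and it applies equally to non-orientable surfaces.

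\subsection{Outline of the paper}
In Section \ref{sec:reciprocity} we show that the generating series of all objects of a two-dimensional category is the reciprocal of a sum over semisimple objects (Theorem \ref{thm:reciprocity}).

In Section \ref{sec:irreducible} we apply this to representations of $\Gamma$ over a finite field, keeping track of determinants (Proposition \ref{prop:count}).

In Section \ref{sec:E} we deduce Theorem \ref{thm:main} and its analogue for $\SL_n(\C)$, and we compare with the known cases.

In Section \ref{sec:equivariant} we prove Theorem \ref{thm:equivariant}. This is the only place where we use the results of \cite{DHS}.

In Section \ref{sec:euler} we calculate Euler characteristics, and in Section \ref{sec:higgs} we count the points of singular moduli spaces of Higgs bundles.

Appendix \ref{sec:appendix} contains the character sums which produce the series $Z$.

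\section{A reciprocity law for semisimple objects}\label{sec:reciprocity}

\subsection{Preliminaries}
Let $\A$ be an essentially small $\F_q$-linear abelian category. We assume that all objects have finite length, and that all groups $\Hom(E,F)$ and $\Ext^1(E,F)$ are finite. Their dimensions are denoted by $\hom(E,F)$ and $\ext^1(E,F)$.

\begin{definition}\label{def:two}
We call $\A$ \emph{two-dimensional} if there are an $\F_q$-linear autoequivalence $\nu$ of $\A$ and a symmetric bilinear form $(-,-)$ on its Grothendieck group such that, for all objects $E$ and $F$,
\begin{equation}\label{eq:euler}
\hom(E,F)-\ext^1(E,F)+\hom(F,\nu E)=(E,F)\,.
\end{equation}
\end{definition}

\begin{example}\label{ex:surface}
Let $\A$ be the category of finite dimensional representations of $\Gamma$ over $\F_q$, and let $\varepsilon$ be the orientation character. Let $\mathcal L$ be the local system $E^\vee\otimes F$ on $\Sigma$. Then $H^0(\Sigma;\mathcal L)=\Hom(E,F)$ and $H^1(\Sigma;\mathcal L)=\Ext^1(E,F)$. By Poincar\'e duality, $H^2(\Sigma;\mathcal L)$ is dual to $\Hom(F,E\otimes\varepsilon)$. Thus $\A$ is two-dimensional, with $\nu E=E\otimes\varepsilon$ and $(E,F)=\chi\cdot\dim E\cdot\dim F$.
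\end{example}

From now on $\A$ is two-dimensional. Sums over objects are taken over isomorphism classes, while sums over subobjects are taken over actual subobjects.

Introduce a variable $z_S$ for each simple object $S$, and let $z^E$ be the product of the variables belonging to the composition factors of $E$. Since the groups $\Ext^1$ are finite, only finitely many objects give the same monomial. Put
\[
\omega(E)=q^{(E,E)/2}z^E,\qquad Z_\A=\sum_E\frac{\omega(E)}{|\Aut E|}\,.
\]
This is a formal power series with real coefficients and constant term $1$.

For a simple object $S$, the ring $\End(S)$ is a finite field. Let $q_S$ be its order. For a semisimple object $V=\bigoplus_SS^{m_S}$ we put
\[
[V]=\prod_S\prod_{i=1}^{m_S}(1-q_S^i)\,.
\]
The subobjects of $S^m$ correspond to the subspaces of $\F_{q_S}^m$. Hence, if $V\cong V'\oplus V''$, the number of subobjects of $V$ isomorphic to $V'$ is
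\begin{equation}\label{eq:grass}
\frac{[V]}{[V']\,[V'']}\,.
\end{equation}

\subsection{Framed objects}
For an object $W$, consider the series which counts objects with a map to $W$:
\[
Z_W=\sum_E\frac{|\Hom(E,W)|}{|\Aut E|}\,\omega(E)\,.
\]
Thus $Z_0=Z_\A$.

\begin{lemma}\label{lem:recursion}
For every object $W$ we have $Z_W=\sum_{W'\subseteq W}\omega(W')\,Z_{\nu W'}$.
\end{lemma}
\begin{proof}
We sort the maps $E\to W$ by their image $W'$. An epimorphism $E\to W'$ is the same as an extension of $W'$ by some object $E'$. For fixed $E'$ and $W'$, these extensions form a groupoid with set of isomorphism classes $\Ext^1(W',E')$, in which every automorphism group is $\Hom(W',E')$. Therefore the maps with image $W'$ contribute
\[
\sum_{E'}\frac{q^{\ext^1(W',E')-\hom(W',E')}}{|\Aut E'|}\,\omega(E'\oplus W')
\]
to $Z_W$. By (\ref{eq:euler}) the exponent of $q$ equals $\hom(E',\nu W')-(W',E')$. Since the form is symmetric, $\omega(E'\oplus W')=q^{(W',E')}\omega(E')\omega(W')$. The two factors $q^{\pm(W',E')}$ cancel, and the contribution is $\omega(W')Z_{\nu W'}$.
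\end{proof}

Thus the obstruction group, which varies with $E'$, has become a new framing. This is why the recursion closes up.

\subsection{The reciprocity law}

\begin{theorem}\label{thm:reciprocity}
In a two-dimensional category,
\[
\frac1{Z_\A}=\sum_{V_1,V_2,\dots}\ \prod_{k\geq1}\frac{\omega\big(\nu^{k-1}(V_k\oplus V_{k+1}\oplus\cdots)\big)}{[V_k]}\,,
\]
where the sum is over all sequences of semisimple objects, almost all of them zero.
\end{theorem}
\begin{proof}
The term $W'=0$ in Lemma \ref{lem:recursion} is $Z_\A$, and in every other term $\omega(W')$ has positive degree. So we may iterate the lemma, and we get
\begin{equation}\label{eq:chains}
Z_W=Z_\A\cdot\sum\omega(W_1)\,\omega(W_2)\cdots\,.
\end{equation}
Here the sum is over all chains of subobjects $W_1\subseteq W$, $W_2\subseteq\nu W_1$, $W_3\subseteq\nu W_2$, and so on, which are eventually zero.

Fix a monomial in the $z_S$, and let $\mathcal S$ be the finite set of simple objects occurring in it. We compare the coefficients of this monomial in (\ref{eq:chains}) for $W=\bigoplus_{S\in\mathcal S}S^N$, as functions of $Q=q^N$. Only objects with composition factors in $\mathcal S$ contribute.

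For such an object $E$, the number $|\Hom(E,W)|$ is $Q$ raised to the power $\sum_{S\in\mathcal S}\hom(E,S)$. This exponent is positive unless $E=0$. Thus the coefficient on the left is a polynomial in $Q$, whose value at $Q=0$ is the corresponding coefficient of the constant series $1$.

On the right, all the $W_k$ are semisimple, and only the choice of $W_1$ depends on $N$. The number of subobjects of $W$ isomorphic to $\bigoplus_SS^{m_S}$ is
\[
\prod_{S}\prod_{i=1}^{m_S}\frac{1-q_S^{N}q_S^{1-i}}{1-q_S^i}\,.
\]
As $q_S^N$ is a positive power of $Q$, this is a polynomial in $Q$ with value $1/[W_1]$ at $Q=0$.

The two polynomials agree for infinitely many values of $Q$, and hence at $Q=0$. For a chain as above, define $V_k$ by $\nu W_k\cong W_{k+1}\oplus\nu^kV_k$. Then $W_k\cong\nu^{k-1}(V_k\oplus V_{k+1}\oplus\cdots)$, so the sequences of isomorphism classes $(W_k)$ and $(V_k)$ determine each other. By (\ref{eq:grass}), and because $[\nu V]=[V]$, the chains with given isomorphism classes are counted at $Q=0$ with total weight
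\[
\frac1{[W_1]}\prod_{k\geq1}\frac{[W_k]}{[W_{k+1}]\,[V_k]}=\prod_{k\geq1}\frac1{[V_k]}\,.
\]
This shows that the product of $Z_\A$ with the right hand side of the theorem has the same coefficient as $1$. Since the monomial was arbitrary, the theorem follows.
\end{proof}

\section{Determination of the number of irreducible representations}\label{sec:irreducible}

We now take for $\A$ the category of Example \ref{ex:surface}. To treat $\SL_n$ together with $\GL_n$, we weight a representation by a character of its determinant.

\begin{definition}
Let $\kappa$ be a complex character of the finite group $\Hom(\Gamma,\F_q^\times)$. The pair $(\F_q,\kappa)$ is \emph{admissible} if either $\Sigma$ is orientable, or $q$ is odd and $\kappa=1$. Its \emph{order} is the order of $\kappa$.
\end{definition}

Let $N_k\colon\F_{q^k}^\times\to\F_q^\times$ be the norm. If $(\F_q,\kappa)$ is admissible of order $e$, then so is $(\F_{q^k},\kappa\circ N_k)$. Indeed, for orientable $\Sigma$ the abelianisation of $\Gamma$ is free and $N_k$ is surjective.

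Put $Z^{(1)}=Z$. For orientable $\Sigma$ and any $e\geq1$ define
\begin{equation}\label{eq:Ze}
Z^{(e)}(q,T)=\prod_{k\geq1}\prod_{m\mid e}P_{-\chi e/m}(q^{km},T^{ek})^{I_{k,m}^{(e)}}\,,
\end{equation}
where
\[
I_{k,m}^{(e)}=\frac1{ek}\sum_{r\mid k}\mu(r)(q^{k/r}-1)\cdot\#\{\xi\in\Z/e\mid r\xi\textnormal{ has order }m\}\,.
\]
For $e=1$ this agrees with (\ref{eq:Zor}). The following is proved in Appendix \ref{sec:appendix}.

\begin{proposition}\label{prop:frobenius}
If $(\F_q,\kappa)$ is admissible of order $e$, then
\[
\sum_{n\geq0}\frac{q^{\chi n^2/2}\,T^n}{|\GL_n(\F_q)|}\sum_{\rho\in\Hom(\Gamma,\GL_n(\F_q))}\kappa(\det\rho)=Z^{(e)}(q,T)\,.
\]
\end{proposition}

Write $e_k=e/\gcd(e,k)$ for the order of $\kappa^k$. Generalising (\ref{eq:K}), we define rational functions $K_n^{(e)}$, with $K^{(e)}_0=1$, by the recursion
\begin{equation}\label{eq:Ke}
\sum_\lambda q^{\chi\langle\lambda,\lambda\rangle/2}\,T^{|\lambda|}\prod_{k\geq1}K^{(e_k)}_{m_k(\lambda)}=\frac1{Z^{(e)}(q,T)}\,.
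\end{equation}
We then define $a^{(e)}=\sum_{n\geq1}a_n^{(e)}T^n$ and $s_n^{(e)}$ by
\begin{equation}\label{eq:ae}
\sum_{n\geq0}K_n^{(e)}T^n=\Exp\Big(\frac{a^{(e)}}{1-q}\Big),\qquad\sum_{n\geq0}s_n^{(e)}T^n=\Exp(a^{(e)})\,.
\end{equation}
None of these rational functions has a pole at a prime power.

For an admissible pair, let $\alpha(\F_q,\kappa;T)=\sum_\rho\kappa(\det\rho)T^{\dim\rho}$, summed over the absolutely irreducible representations over $\F_q$.

\begin{lemma}\label{lem:galois}
With $V$ running over the semisimple representations over $\F_q$,
\begin{align*}
\sum_V\frac{\kappa(\det V)}{[V]}\,T^{\dim V}&=\exp\sum_{k\geq1}\frac{\alpha(\F_{q^k},\kappa\circ N_k;T^k)}{k(1-q^k)}\,,\\
\sum_V\kappa(\det V)\,T^{\dim V}&=\exp\sum_{k\geq1}\frac{\alpha(\F_{q^k},\kappa\circ N_k;T^k)}{k}\,.
\end{align*}
\end{lemma}
\begin{proof}
Both left hand sides are products over the simple objects $S$. Put $x_S=\kappa(\det S)T^{\dim S}$. By Euler's identity, the factor belonging to $S$ in the first of them is
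\[
\sum_{m\geq0}\frac{x_S^m}{(1-q_S)\cdots(1-q_S^m)}=\exp\sum_{r\geq1}\frac{x_S^r}{r(1-q_S^r)}\,.
\]
In the second it is $\exp\sum_rx_S^r/r$.

The simple objects with $q_S=q^d$ correspond to the Frobenius orbits of size $d$ of irreducible representations over $\overline{\F}_q$. A member $\rho$ of such an orbit is defined over $\F_{q^k}$ if and only if $k=dr$ for some $r$. In that case $k\dim\rho=r\dim S$ and $N_k(\det\rho)=(\det S)^r$. Hence
\[
\alpha(\F_{q^k},\kappa\circ N_k;T^k)=\sum_{dr=k}\ \sum_{q_S=q^d}d\,x_S^r\,,
\]
and both formulas follow from $d/k=1/r$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $(\F_q,\kappa)$ be admissible of order $e$. The sum of $\kappa(\det V)$ over the $n$-dimensional representations $V$ over $\F_q$ which are absolutely irreducible is $a_n^{(e)}(q)$. The sum over those which are semisimple is $s_n^{(e)}(q)$.
\end{proposition}
\begin{proof}
There are finitely many simple objects of each dimension, so we may substitute $z_S=\kappa(\det S)T^{\dim S}$ in Theorem \ref{thm:reciprocity}. By Proposition \ref{prop:frobenius}, the series $Z_\A$ becomes $Z^{(e)}(q,T)$.

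On the right hand side, let $\lambda$ be the partition with $m_k(\lambda)=\dim V_k$. The powers of $q$ in the factors $\omega$ multiply to $q^{\chi\langle\lambda,\lambda\rangle/2}$. The object $V_k$ occurs in $k$ of these factors, so it contributes $\kappa^k(\det V_k)T^{k\dim V_k}$. The functor $\nu$ plays no role here, because either $\nu$ is the identity or $\kappa=1$. Let $K_m(\F_q,\kappa)$ be the sum of $\kappa(\det V)/[V]$ over the semisimple $V$ of dimension $m$. We obtain
\[
\sum_\lambda q^{\chi\langle\lambda,\lambda\rangle/2}\,T^{|\lambda|}\prod_{k\geq1}K_{m_k(\lambda)}(\F_q,\kappa^k)=\frac1{Z^{(e)}(q,T)}\,.
\]
This is the recursion (\ref{eq:Ke}). By induction on $n$, for all admissible pairs at once, $K_n(\F_q,\kappa)=K_n^{(e)}(q)$.

Now compare the first formula of Lemma \ref{lem:galois} with (\ref{eq:ae}). The terms with $k\geq2$ contribute to $T^n$ only through representations of dimension less than $n$. A second induction therefore gives $\alpha(\F_q,\kappa;T)=a^{(e)}(q,T)$. The second formula of the lemma then gives the claim about $s_n^{(e)}$.
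\end{proof}

\section{Determination of the $E$-polynomials}\label{sec:E}

We use the following theorem of Katz \cite[Appendix]{HRV}. Let $X$ be a separated scheme of finite type over a finitely generated subring $\mathcal O\subseteq\C$. Suppose there is a polynomial $f$ such that $X$ has $f(q)$ points over $\F_q$ for every homomorphism $\mathcal O\to\F_q$. Then $f\in\Z[q]$ and $E(X_\C)=f$. It is enough that $f$ be a rational function over $\Q$, because a rational function with integer values at infinitely many integers is a polynomial.

The varieties $R_n$ and $M_n$ have models over $\Z$, which we denote by the same letters. By \cite{Seshadri}, the points of $M_n$ over $\overline{\F}_q$ are the closed orbits in $R_n(\overline{\F}_q)$, that is, the semisimple representations. Such a point is fixed by Frobenius exactly when its multiplicities are constant on Frobenius orbits. Thus $M_n(\F_q)$ is the set of semisimple $n$-dimensional representations over $\F_q$.

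\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:count} with $\kappa=1$. It shows that $a_n=a_n^{(1)}$ counts the absolutely irreducible representations, and that $|M_n(\F_q)|=s_n^{(1)}(q)$ for all odd $q$. By Katz's theorem over $\Z[1/2]$, we have $s_n^{(1)}\in\Z[q]$ and $E(M_n)=s_n^{(1)}$. Since $\Log$ maps $1+T\Z[q][[T]]$ to $T\Z[q][[T]]$, the $a_n$ lie in $\Z[q]$ as well.
\end{proof}

Now let $\Sigma$ be orientable of genus $g\geq1$. Let $r$ divide $n$, and let $C_r\subseteq\C^\times$ be the group of $r$-th roots of unity. The group $\Hom(\Gamma,C_r)=C_r^{2g}$ acts on the $\SL_n(\C)$-character variety by tensor product, and we put
\[
M_{n,r}=\big(\Hom(\Gamma,\SL_n(\C))\git\SL_n(\C)\big)/C_r^{2g}\,.
\]
This is the part of the character variety of $\SL_n(\C)/C_r$ which consists of representations that lift to $\SL_n(\C)$. Let $J_{2g}(e)=\sum_{d\mid e}\mu(e/d)d^{2g}$.

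\begin{theorem}\label{thm:sl}
For all $n\geq1$ and $r\mid n$,
\[
E(M_{n,r})=\frac1{(q-1)^{2g}}\sum_{e\mid(n/r)}J_{2g}(e)\,s_n^{(e)}\,.
\]
\end{theorem}
\begin{proof}
We work over $\Z[1/n,e^{2\pi i/n}]$, so that $q\equiv1$ modulo $n$. Let $D=\Hom(\Gamma,\F_q^\times)$. For a character $\kappa$ of $D$, let $s(\kappa)$ be the sum of $\kappa(\det V)$ over $V\in M_n(\F_q)$. Tensoring with $\eta\in D$ permutes $M_n(\F_q)$ and multiplies each term by $\kappa(\eta)^n$. Hence $s(\kappa)=0$ unless $\kappa^n=1$.

The number of points of the quotient $M_{n,r}$ is the average, over $\xi\in C_r^{2g}$, of the number of semisimple $\rho$ over $\overline{\F}_q$ with $\det\rho=1$ and $\mathrm{Frob}(\rho)\cong\xi\otimes\rho$. Choose $\eta\colon\Gamma\to\overline{\F}_q^\times$ with $\eta^{q-1}=\xi^{-1}$, and put $\delta=\eta^n\in D$. Then $\rho\mapsto\eta\otimes\rho$ identifies these $\rho$ with the $V\in M_n(\F_q)$ of determinant $\delta$. Their number is
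\[
\frac1{(q-1)^{2g}}\sum_{\kappa^n=1}\kappa(\delta)^{-1}s(\kappa)\,.
\]
We have $\delta^{(q-1)/n}=\xi^{-1}$. So as $\xi$ runs through $C_r^{2g}$, the class of $\delta$ runs once through the subgroup $D^{n/r}/D^n$ of $D/D^n$. Taking the average removes all $\kappa$ except those with $\kappa^{n/r}=1$. There are $J_{2g}(e)$ characters of order $e$, and for each of them $s(\kappa)=s_n^{(e)}(q)$ by Proposition \ref{prop:count}. Katz's theorem finishes the proof.
\end{proof}

\begin{example}
Write $1/Z=\sum_nY_nT^n$ and $v=q^{-\chi/2}$. Up to rank four, (\ref{eq:K}) reads
\begin{align*}
K_1&=vY_1,\qquad K_2=v^4Y_2-v^2K_1,\qquad K_3=v^9Y_3-v^4K_1^2-v^6K_1,\\
K_4&=v^{16}Y_4-v^6K_1K_2-v^8K_2-v^{10}K_1^2-v^{12}K_1\,.
\end{align*}
For orientable $\Sigma$ put $c=2g-2$. In rank two, Theorem \ref{thm:sl} gives
\begin{align*}
E(M_{2,2})&=(1+q^c)(q^2-1)^c-q^c+\tfrac12q^{c+1}\big((q+1)^c-(q-1)^c\big)\\
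&\qquad+\tfrac12q\big((q+1)^{c+1}+(q-1)^{c+1}\big)\,,\\
E(M_{2,1})&=E(M_{2,2})+(2^{2g}-1)\,q^c\big(\tfrac12(q+1)^c+\tfrac12(q-1)^c-1\big)\,,
\end{align*}
in agreement with \cite{MM, BH}. For $g=2$ the last polynomial is $q^6+17q^4+q^2+1$.
\end{example}

\begin{example}
If $\chi=0$, the left hand side of (\ref{eq:K}) is $\prod_{k\geq1}\sum_nK_nT^{kn}$. For the torus we find $\sum_na_nT^n=(q-1)^2T$, so that $\sum_nK_nT^n=\Exp((1-q)T)$. This is the generating function for the weight series of the invariant rings in \cite{Baird, Grit}, so Theorem \ref{thm:equivariant} holds in genus one too. For the Klein bottle we find $\sum_na_nT^n=2(q-1)T+(q-1)(q-2)T^2$, as one can also see by inducing characters from $\Z^2$.
\end{example}

\section{The equivariant cohomology}\label{sec:equivariant}

In this section $\Sigma$ is orientable of genus $g\geq2$. Let $\pi\colon R_n\to M_n$ be the quotient map. We write $(q)_n=\prod_{i=1}^n(1-q^i)$, and we let $\gamma_n(q)$ be the polynomial $|\GL_n(\F_q)|$. Since $\GL_n(\C)$ is connected, the Serre spectral sequence gives
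\[
K_n^\ast:=w\big(H^\ast_{\GL_n(\C)}(R_n)\big)=w\big(H^\ast(R_n)\big)/(q)_n\,.
\]
As $R_n$ is singular, this is not determined by its number of points. Our plan is to read Theorem \ref{thm:reciprocity} as an identity between sheaves on $M_n$, and then to take cohomology without supports. Define
\[
Z^\ast(q,T)=\sum_{n\geq0}\frac{q^{(1-g)n^2}}{\gamma_n(q)}\,w\big(H^\ast(M_n;R\pi_!\Q)\big)\,T^n\,.
\]

\begin{lemma}\label{lem:sheaves}
The $K_n^\ast$ satisfy (\ref{eq:K}) with $Z^\ast$ in place of $Z$.
\end{lemma}
\begin{proof}
We fix $n$ and check the coefficient of $T^n$. Only ranks $m\leq n$ are involved.

Over $\C$, the variety $R_m$ deformation retracts over $M_m$ onto its Kempf--Ness set \cite{Neeman, Schwarz}. This set is proper over $M_m$, and its fibre over a point is homotopy equivalent to the closed orbit above that point. So the stalk of $R\pi_\ast\Q$ is the cohomology of the closed orbit. Equivalently, over each Luna stratum of $M_m$, the complex $R\pi_\ast\Q$ restricts isomorphically to the direct image from the bundle of closed orbits. By generic base change \cite[Th.\ finitude, 1.9]{SGA}, the same is true for $\ell$-adic sheaves in every sufficiently large characteristic $p$.

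The groups $H^\ast(R_m)$ and $H^\ast(M_m;R\pi_!\Q)$ are cohomology groups of pairs of varieties, the second by a compactification of $\pi$. For large $p$ their weight polynomials are therefore the same over $\C$ and over $\overline{\F}_p$ \cite{Deligne}. Fix such a $p$, and let $q$ be a power of it.

Let $V\in M_m(\F_q)$. The closed orbit above $V$ is the quotient of $\GL_m$ by the connected group $\Aut(V)$, which is a product of Weil restrictions of general linear groups. The alternating trace of Frobenius is $(q)_m$ on the cohomology of $\GL_m$, and it is $[V]$ on the cohomology of $\Aut(V)$. Hence its traces on the stalks at $V$ of $R\pi_\ast\Q_\ell$ and $R\pi_!\Q_\ell$ are
\[
\frac{(q)_m}{[V]}\qquad\textnormal{and}\qquad\gamma_m(q)\sum_{z^E=z^V}\frac1{|\Aut E|}\,,
\]
respectively. The second is just the number of points of the fibre.

For $m_0+|\lambda|=n$ consider the finite morphism
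\[
\sigma_\lambda\colon M_{m_0}\times\prod_{k\geq1}M_{m_k(\lambda)}\to M_n,\qquad(V_0,V_1,V_2,\dots)\mapsto V_0\oplus\bigoplus_{k\geq1}V_k^{\oplus k}\,.
\]
Multiply the identity of Theorem \ref{thm:reciprocity} by $Z_\A$. For $n\geq1$, its coefficients at the monomials $z^V$ with $V\in M_n(\F_q)$ say that the trace function of
\begin{equation}\label{eq:sheafidentity}
\sum_{m_0+|\lambda|=n}\frac{q^{(1-g)(m_0^2+\langle\lambda,\lambda\rangle)}}{\gamma_{m_0}(q)\prod_k(q)_{m_k(\lambda)}}\;\sigma_{\lambda\ast}\big(R\pi_!\Q_\ell\boxtimes R\pi_\ast\Q_\ell\boxtimes R\pi_\ast\Q_\ell\boxtimes\cdots\big)
\end{equation}
vanishes. Clear the denominators, and interpret multiplication by $q$ as a Tate twist. Then (\ref{eq:sheafidentity}) is a class in the Grothendieck group of $\ell$-adic sheaves on $M_n$ over $\F_p$, whose trace functions over all finite extensions vanish. Such a class is zero \cite[Th\'eor\`eme 1.1.2]{Laumon}. We now apply $H^\ast(M_n;-)$ and take weight polynomials. By the K\"unneth formula, the result is the required identity.
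\end{proof}

It remains to compare $Z^\ast$ with $Z$. For this we quote the integrality theorem of Davison, Hennecart and Schlegel Mejia \cite{DHS}. Let $\bar\pi$ be the map from the stack $[R_n/\GL_n(\C)]$ to $M_n$, let $\mathbb D$ be Verdier duality, and let $\mathbb L=H^\ast_c(\C)$. For $g\geq2$ there is an isomorphism of complexes of mixed Hodge modules on $\bigsqcup_nM_n$,
\begin{equation}\label{eq:dhs}
\bigoplus_{n\geq0}R\bar\pi_\ast\mathbb D\Q\otimes\mathbb L^{(g-1)n^2}\cong\Sym\big(\mathcal B\otimes H^\ast(B\C^\times)\big)\,.
\end{equation}
Here $\Sym$ refers to the tensor product induced by direct sum of representations. The object $\mathcal B=\bigoplus_{n\geq1}\mathcal B_n$ is the free Lie algebra on the intersection complexes of the $M_n$, normalised to be self-dual. All we need to know about it is that $\mathbb D\mathcal B\cong\mathcal B$.

\begin{lemma}\label{lem:selfdual}
We have $Z^\ast=Z$.
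\end{lemma}
\begin{proof}
Let $b(q,T)=\sum_nw(H^\ast(M_n;\mathcal B_n))T^n$. By self-duality, the same series with compact supports is $b(q^{-1},T)$.

Passing from the stack to its $\GL_n(\C)$-torsor $R_n$ multiplies the weight series of the cohomology of $R\bar\pi_\ast\mathbb D\Q$ by $q^{-n^2}(q)_n=\gamma_n(q^{-1})$, with or without compact supports on $M_n$. Moreover, $H^\ast(M_n;R\pi_\ast\mathbb D\Q)$ is dual to $H^\ast_c(R_n)$, and $H^\ast_c(M_n;R\pi_\ast\mathbb D\Q)$ is dual to $H^\ast(M_n;R\pi_!\Q)$. By Proposition \ref{prop:frobenius} and Katz's theorem, $w(H^\ast_c(R_n))$ is the polynomial $|R_n(\F_q)|$. Taking the cohomology of (\ref{eq:dhs}), first without and then with compact supports, we therefore get
\[
Z(q^{-1},T)=\Exp\Big(\frac{b(q,T)}{1-q}\Big),\qquad Z^\ast(q^{-1},T)=\Exp\Big(\frac{b(q^{-1},T)}{1-q}\Big)\,.
\]
The first equation and (\ref{eq:Zor}) give $b=(q-2+q^{-1})\Log P_{2g-2}(q^{-1},T)$.

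Let $\lambda'$ be the transpose of $\lambda$. The hook lengths of $\lambda$ add up to $\frac12(\langle\lambda,\lambda\rangle+\langle\lambda',\lambda'\rangle)$, so $H_\lambda(q^{-1})=\pm H_{\lambda'}(q)$. Hence $P_{2g-2}$, and with it $b$, is invariant under $q\mapsto q^{-1}$. The two right hand sides are therefore equal.
\end{proof}

Since (\ref{eq:K}) has a unique solution, Lemmas \ref{lem:sheaves} and \ref{lem:selfdual} prove Theorem \ref{thm:equivariant}.

\section{Setting $q=1$}\label{sec:euler}

At $q=1$ the recursion can be solved in closed form. Let $\Sigma$ be orientable of genus $g\geq2$, let $\varphi$ be Euler's function, and put
\[
\beta(j)=\sum_{i\mid j}\mu(j/i)\,\varphi(i)\,i^{2g-3}\,.
\]

\begin{theorem}\label{thm:euler}
For all $n\geq1$ and $r\mid n$, the Euler characteristic of $M_{n,r}$ is
\[
\sum_{jk=n}\gcd(j,n/r)^{2g}\,\beta(j)\,\varphi(k)\,k^{2g-2}\,.
\]
\end{theorem}
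\begin{proof}
We expand in $t=q-1$, coefficientwise in $T$. The polynomial $H_\lambda$ vanishes to order $|\lambda|$ at $q=1$, and each $I^{(e)}_{k,m}$ is divisible by $t$. As $g\geq2$, the only terms of order less than $2g$ in $\log Z^{(e)}$ come from $m=e$ and $\lambda=(1)$. The element $r\xi\in\Z/e$ has order $e$ exactly when $\xi$ does and $\gcd(r,e)=1$. Hence
\[
I^{(e)}_{k,e}=t\,\frac{\varphi(e)}e\sum_{r\mid k,\ \gcd(r,e)=1}\frac{\mu(r)}r+O(t^2)=t\,\frac{\varphi(ek)}{ek}+O(t^2)\,.
\]
Also $H_{(1)}(q^{ek})=ekt+O(t^2)$. It follows that
\[
\frac1{Z^{(e)}}=1-t^{2g-1}\sum_{e\mid n}\varphi(n)\,n^{2g-3}\,T^n+O(t^{2g})\,,
\]
where the sum is over the positive multiples $n$ of $e$.

By (\ref{eq:Ke}) and induction, $K_n^{(e)}=-\bar K_n^{(e)}t^{2g-1}+O(t^{2g})$ for $n\geq1$, with $\bar K^{(e)}_n\in\Q$. Only the partitions with all parts equal contribute to this order. Thus $\sum_{k\mid n}\bar K_{n/k}^{(e_k)}$ equals $\varphi(n)n^{2g-3}$ if $e\mid n$, and it equals zero otherwise. For $k\mid n$, the conditions $e_k\mid(n/k)$ and $e\mid n$ are equivalent. So the solution is $\bar K_n^{(e)}=\beta(n)$ if $e\mid n$, and $\bar K^{(e)}_n=0$ otherwise.

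By (\ref{eq:ae}), $a_n^{(e)}$ and $s_n^{(e)}$ vanish to order at least $2g$. Their coefficients $\bar a_n^{(e)}$ and $\bar s_n^{(e)}$ of $t^{2g}$ satisfy
\[
\bar K_n^{(e)}=\sum_{k\mid n}k^{2g-2}\,\bar a_{n/k}^{(e)},\qquad\bar s_n^{(e)}=\sum_{k\mid n}k^{2g-1}\,\bar a_{n/k}^{(e)}\,.
\]
Eliminating $\bar a^{(e)}$ gives $\bar s_n^{(e)}=\sum_{jk=n}\bar K_j^{(e)}\varphi(k)k^{2g-2}$. By Theorem \ref{thm:sl}, the Euler characteristic is $\sum_{e\mid(n/r)}J_{2g}(e)\bar s_n^{(e)}$. The claim follows from $\sum_{e\mid d}J_{2g}(e)=d^{2g}$.
\end{proof}

For $r=1$ this is the Dirichlet series stated in the introduction. For $r=n$, that is for $\PGL_n(\C)$, the Dirichlet series is $\zeta(s-2g+1)/(\zeta(s)\zeta(s-2g+3))$.

\begin{example}
For a prime $p$, the $\SL_p(\C)$-character variety has Euler characteristic $(p-1)p^{4g-3}-(p^2-p+1)p^{2g-2}$. The cases $p=2,3$ agree with \cite{MM, BH}. In genus two, the Euler characteristics of $M_{4,1}$ and $M_{4,4}$ are $1632$ and $42$.
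\end{example}

\section{Higgs bundles}\label{sec:higgs}

Theorem \ref{thm:reciprocity} applies to other singular symplectic moduli spaces. We spell out the case closest to $M_n$. Let $C$ be a smooth projective geometrically connected curve of genus $g\geq1$ over $\F_q$, with Weil numbers $\alpha_1,\dots,\alpha_{2g}$. We extend $\Exp$ by letting its $k$-th term raise the $\alpha_i$ to the $k$-th power too.

Fix a slope $\tau\in\Q$, and let $\A$ be the category of semistable Higgs bundles of slope $\tau$ on $C$. Let $A_{g,n}(q,\alpha)$ be the polynomial which counts absolutely indecomposable vector bundles of rank $n$, given explicitly in \cite[Theorem 1.1]{Mellit}. By \cite{MS, Mellit} (see also \cite[Section 4.2]{MO}),
\begin{equation}\label{eq:higgs}
\sum_{E\in\A}\frac{q^{(1-g)(\mathrm{rk}\,E)^2}}{|\Aut E|}\,T^{\mathrm{rk}\,E}=\Exp\Big(\frac q{q-1}\sum_{n\geq1,\ n\tau\in\Z}A_{g,n}T^n\Big)\,.
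\end{equation}

\begin{addendum}
Define $K_n$ and $a_n$ by (\ref{eq:K}) and (\ref{eq:a}), with $\chi=2-2g$ and with $Z$ replaced by the right hand side of (\ref{eq:higgs}). Then $a_n$ is the number of geometrically stable Higgs bundles of rank $n$ and slope $\tau$ over $\F_q$. The generating series of the numbers of polystable ones is $\Exp(\sum_na_nT^n)$.
\end{addendum}
\begin{proof}
The category $\A$ is abelian of finite length, its simple objects are the stable Higgs bundles, and it is closed under extensions. Extension groups of Higgs bundles are the hypercohomology groups of a two-term complex \cite{GK}. Serre duality and Riemann--Roch then give (\ref{eq:euler}), with $\nu$ the identity and $(E,F)=(2-2g)\,\mathrm{rk}\,E\cdot\mathrm{rk}\,F$. The proofs of Lemma \ref{lem:galois} and Proposition \ref{prop:count} now apply with $\kappa=1$, with rank in place of dimension, and with (\ref{eq:higgs}) in place of Proposition \ref{prop:frobenius}.
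\end{proof}

\appendix

\section{Characters of $\GL_n(\F_q)$ and the series $Z$}\label{sec:appendix}

This appendix proves Proposition \ref{prop:frobenius}. For $\kappa=1$ the result is in \cite{HRV} in the orientable case and in \cite{LRV} in the non-orientable case. Related sums for $\SL_n$ appear in \cite{Mereb}. We give the argument in order to fix the normalisations.

\begin{lemma}\label{lem:twisted}
Let $G$ be a finite group, and let $\theta$ be a linear character of $G$. Let $\theta_1,\theta_1',\dots,\theta_g,\theta_g'$ be powers of $\theta$ which generate the same group as $\theta$. Then
\[
\frac1{|G|}\sum_{[x_1,y_1]\cdots[x_g,y_g]=1}\ \prod_{j=1}^g\theta_j(x_j)\theta_j'(y_j)=\sum_{\varrho\cong\varrho\otimes\theta}\Big(\frac{|G|}{\dim\varrho}\Big)^{2g-2},
\]
where $\varrho$ runs over the irreducible complex representations of $G$.
\end{lemma}
\begin{proof}
Let $\varrho$ be irreducible of dimension $d$, and put $L_j=\sum_{x,y}\theta_j(x)\theta'_j(y)\varrho([x,y])$. By Schur's lemma, the sum over $x$ vanishes unless $\varrho\cong\varrho\otimes\theta_j$, and the sum over $y$ vanishes unless $\varrho\cong\varrho\otimes\theta_j'$. So $L_1\cdots L_g=0$ unless $\varrho\cong\varrho\otimes\theta$.

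In the remaining case choose $U$ with $U\varrho(x)U^{-1}=\theta(x)\varrho(x)$, and write $\theta_j=\theta^a$. The orthogonality relations give
\[
\sum_x\theta_j(x)\varrho(xyx^{-1})=\frac{|G|}d\tr(U^{-a}\varrho(y))\,U^a,\qquad\sum_y\tr(U^{-a}\varrho(y))\varrho(y)^{-1}=\frac{|G|}d\,U^{-a}\,.
\]
Since $\theta_j'(y)\varrho(y)$ is conjugate to $\varrho(y)$ by a power of $U$, we have $\theta'_j(y)\tr(U^{-a}\varrho(y))=\tr(U^{-a}\varrho(y))$. Hence $L_j$ is the scalar $(|G|/d)^2$. Now use that the indicator function of $1\in G$ is $|G|^{-1}\sum_\varrho\dim\varrho\cdot\tr\varrho$.
\end{proof}

Let $G=\GL_n(\F_q)$. We recall Green's classification \cite[Chapter IV]{Macdonald}. Let $\Theta$ be the direct limit of the character groups of the $\F_{q^k}^\times$. As a group with the Frobenius action $\gamma\mapsto\gamma^q$, it is isomorphic to $\overline{\F}_q^\times$. The irreducible representations of $G$ correspond to the Frobenius invariant functions $\Lambda$ from $\Theta$ to partitions with $\sum_\gamma|\Lambda(\gamma)|=n$. With a suitable convention on transposes,
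\begin{equation}\label{eq:green}
\frac{|G|}{\dim\varrho_\Lambda}=q^{n^2/2}\prod_{O}H_{\Lambda(O)}(q^{|O|})\,,
\end{equation}
the product being over the Frobenius orbits $O\subseteq\Theta$. Tensoring with a character of the determinant translates $\Lambda$ by that character, and dualising composes $\Lambda$ with inversion.

\begin{proof}[Proof of Proposition \ref{prop:frobenius}]
Suppose first that $\Sigma$ is orientable. Then $\kappa$ is a $2g$-tuple of characters of $\F_q^\times$, and these generate the cyclic subgroup $\Theta[e]\subseteq\Theta$ of order $e$. By Lemma \ref{lem:twisted} and (\ref{eq:green}), the series to be computed is the sum of $\prod_OH_{\Lambda(O)}(q^{|O|})^{-\chi}\,T^{|O||\Lambda(O)|}$ over all $\Lambda$ which are invariant under both Frobenius and $\Theta[e]$. It is therefore a product over the joint orbits.

Let $\gamma\in\Theta$, and suppose that the Frobenius orbit of $\gamma^e$ has size $k$. Then $\xi=\gamma^{q^k-1}$ lies in $\Theta[e]$. If $\xi$ has order $m$, the joint orbit of $\gamma$ consists of $e/m$ Frobenius orbits of size $km$. Its factor in the product is $P_{-\chi e/m}(q^{km},T^{ek})$.

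Let $f_k(\xi)$ be the number of $\gamma$ with given $k$ and $\xi$. The equation $\gamma^{q^k-1}=\xi$ has $q^k-1$ solutions, and sorting them by the size of the orbit of $\gamma^e$ gives
\[
q^k-1=\sum_{r\mid k}\ \sum_{\eta^r=\xi}f_{k/r}(\eta)\,.
\]
By M\"obius inversion, $f_k(\xi)=\sum_{r\mid k}\mu(r)(q^{k/r}-1)\#\{\eta\in\Theta[e]\mid\eta^r=\xi\}$. A joint orbit has $ek$ elements, so the number of joint orbits with given $k$ and $m$ is $I_{k,m}^{(e)}$. This proves (\ref{eq:Ze}).

Now suppose that $\Sigma$ is not orientable and that $q$ is odd. All Schur indices of $G$ equal one \cite[Section 12]{Zelevinsky}, so every self-dual irreducible representation has Frobenius--Schur indicator $+1$. The formula of Frobenius and Schur then reads
\[
\frac{|\Hom(\Gamma,G)|}{|G|}=\sum_{\varrho\cong\varrho^\vee}\Big(\frac{|G|}{\dim\varrho}\Big)^{-\chi}.
\]
The series is thus a product over the joint orbits of Frobenius and inversion, which are of three kinds.

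The two fixed points $\pm1$ each contribute $P_{-\chi}(q,T)$. Any other Frobenius orbit which is stable under inversion has even size $2k$, and it contributes $P_{-\chi}(q^{2k},T^{2k})$. The $q^k-1$ solutions $\gamma\neq\pm1$ of $\gamma^{q^k+1}=1$ make up the stable orbits of size $2j$ with $k/j$ an odd integer. So the number of stable orbits of size $2k$ is $A_k$. Of the $I_k$ Frobenius orbits of size $k$, the remaining ones form $B_k$ pairs, and each pair contributes $P_{-2\chi}(q^k,T^{2k})$. This proves (\ref{eq:Znon}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. F. Atiyah and R. Bott. The Yang--Mills equations over Riemann surfaces. \emph{Philos. Trans. Roy. Soc. London Ser. A}, 308:523--615, 1983.

\bibitem{Baird} T. Baird. Cohomology of the space of commuting $n$-tuples in a compact Lie group. \emph{Algebr. Geom. Topol.}, 7:737--754, 2007.

\bibitem{BH} D. Baraglia and P. Hekmati. Arithmetic of singular character varieties and their $E$-polynomials. \emph{Proc. Lond. Math. Soc.}, 114:293--332, 2017.

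\bibitem{BSV} T. Bozec, O. Schiffmann and E. Vasserot. On the number of points of nilpotent quiver varieties over finite fields. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 53, 2020.

\bibitem{DWWW} G. Daskalopoulos, J. Weitsman, R. Wentworth and G. Wilkin. Morse theory and hyperk\"ahler Kirwan surjectivity for Higgs bundles. \emph{J. Differential Geom.}, 87:81--115, 2011.

\bibitem{Davison} B. Davison. Purity and 2-Calabi--Yau categories. \emph{Invent. Math.}, 238, 2024.

\bibitem{DHS} B. Davison, L. Hennecart and S. Schlegel Mejia. BPS Lie algebras for totally negative 2-Calabi--Yau categories and nonabelian Hodge theory for stacks. arXiv:2212.07668.

\bibitem{Deligne} P. Deligne. Poids dans la cohomologie des vari\'et\'es alg\'ebriques. In \emph{Proc. ICM Vancouver 1974}, vol. 1, pages 79--85.

\bibitem{SGA} P. Deligne. \emph{Cohomologie \'etale (SGA $4\frac12$)}. Lecture Notes in Math. 569. Springer, 1977.

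\bibitem{FNZ} C. Florentino, A. Nozad and A. Zamora. Generating series for the $E$-polynomials of $\GL(n,\C)$-character varieties. \emph{Math. Nachr.}, 296, 2023.

\bibitem{GK} P. Gothen and A. King. Homological algebra of twisted quiver bundles. \emph{J. London Math. Soc.}, 71:85--99, 2005.

\bibitem{Grit} S. Gritschacher. The equivariant cohomology ring of the representation variety $\Hom(\Z^2,\GL_n(\C))$. arXiv:2601.00683.

\bibitem{Hausel} T. Hausel. Kac's conjecture from Nakajima quiver varieties. \emph{Invent. Math.}, 181:21--37, 2010.

\bibitem{HRV} T. Hausel and F. Rodriguez-Villegas. Mixed Hodge polynomials of character varieties. With an appendix by N. M. Katz. \emph{Invent. Math.}, 174:555--624, 2008.

\bibitem{Hua} J. Hua. Counting representations of quivers over finite fields. \emph{J. Algebra}, 226:1011--1033, 2000.

\bibitem{Laumon} G. Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES}, 65:131--210, 1987.

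\bibitem{LRV} E. Letellier and F. Rodriguez-Villegas. $E$-series of character varieties of non-orientable surfaces. \emph{Ann. Inst. Fourier}, 73, 2023.

\bibitem{LMN} M. Logares, V. Mu\~noz and P. E. Newstead. Hodge polynomials of $\SL(2,\C)$-character varieties for curves of small genus. \emph{Rev. Mat. Complut.}, 26:635--703, 2013.

\bibitem{Macdonald} I. G. Macdonald. \emph{Symmetric functions and Hall polynomials}. Oxford University Press, second edition, 1995.

\bibitem{MM} J. Mart\'inez and V. Mu\~noz. $E$-polynomials of the $\SL(2,\C)$-character varieties of surface groups. \emph{Int. Math. Res. Not.}, 2016.

\bibitem{Mellit} A. Mellit. Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures). \emph{Invent. Math.}, 221:301--327, 2020.

\bibitem{Mereb} M. Mereb. On the $E$-polynomials of a family of $\SL_n$-character varieties. \emph{Math. Ann.}, 363:857--892, 2015.

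\bibitem{MO} S. Mozgovoy and R. O'Gorman. Counting twisted Higgs bundles. arXiv:1901.02439.

\bibitem{MR} S. Mozgovoy and M. Reineke. Arithmetic of character varieties of free groups. \emph{Internat. J. Math.}, 26, 2015.

\bibitem{MS} S. Mozgovoy and O. Schiffmann. Counting Higgs bundles and type $A$ quiver bundles. \emph{Compos. Math.}, 156:744--769, 2020.

\bibitem{Neeman} A. Neeman. The topology of quotient varieties. \emph{Ann. of Math.}, 122:419--459, 1985.

\bibitem{Schwarz} G. W. Schwarz. The topology of algebraic quotients. In \emph{Topological methods in algebraic transformation groups}, Progr. Math. 80, pages 135--151. Birkh\"auser, 1989.

\bibitem{Seshadri} C. S. Seshadri. Geometric reductivity over arbitrary base. \emph{Adv. Math.}, 26:225--274, 1977.

\bibitem{Zamora} A. Zamora. $e$-polynomials of character varieties. arXiv:2606.26767.

\bibitem{Zelevinsky} A. V. Zelevinsky. \emph{Representations of finite classical groups}. Lecture Notes in Math. 869. Springer, 1981.

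\end{thebibliography}

\end{document}
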